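\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\HH}{\mathcal H^{d-1}}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\mm}{\mathfrak m}

\begin{document}

\title[Alexandrov theorem for the Riesz functional]{Alexandrov theorem for the Riesz functional: rigidity without symmetry of the kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Rigidity results, nonlocal mean curvature, Riesz rearrangement inequality, ellipsoids, sets of finite perimeter.}
\subjclass[2020]{53C24, 49Q15, 26D15, 52A40.}

\begin{abstract}
We classify the volume-constrained critical points of the Riesz functional $(\chi_{E_1}*\dots*\chi_{E_m})(0)$, $m\geq3$, among indecomposable sets of finite perimeter in $\R^d$. Every critical point with positive value is a global maximizer: either the sets are homothetic ellipsoids whose centres add up to zero, or one of them contains the reflected sum of the others. For decomposable sets the same alternative holds component by component. No convexity, smoothness, symmetry or nondegeneracy is assumed. We deduce an Alexandrov theorem for the nonlocal mean curvature in which the kernel is required to be critical instead of radial, and its symmetry becomes part of the conclusion.
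\end{abstract}

\maketitle

\section{Introduction}

Let $h:\R^d\to\R_+$ be an even integrable kernel, with $d\geq2$. In terms of the covariogram $g_\Om(z):=|\Om\cap(\Om+z)|$, the {\it nonlocal $h$-perimeter} of a set $\Om$ of finite measure is
\begin{equation}\label{f:per}
P_h(\Om):=\int_\Om\int_{\Om^c}h(x-y)\,dx\,dy=|\Om|\,\|h\|_{L^1}-\int_{\R^d}h\,g_\Om\,.
\end{equation}
Its first variation is the {\it nonlocal $h$-mean curvature} $\|h\|_{L^1}-2\,h*\chi_\Om$. Accordingly, $\Om$ is called {\it $h$-critical} when $h*\chi_\Om$ is constant on its essential boundary.

The model for the rigidity of such sets is Alexandrov's characterization of spheres \cite{Al}, which Delgadino and Maggi extended to sets of finite perimeter \cite{DM}. Its fractional version for regular sets is due to Cabr\'e, Fall, Sol\`a-Morales and Weth \cite{CFSW} and to Ciraolo, Figalli, Maggi and Novaga \cite{CFMN}. Bucur and Fragal\`a showed that nondegenerate measurable $h$-critical sets are unions of equal balls, first when $h$ is the characteristic function of a ball \cite{BF1}, and then for radial non-increasing kernels with an improved integrability property \cite{BF2}. Smooth sets and general radial kernels are treated by Cygan and Grzywny \cite{CG}. All these nonlocal results rely on moving planes, and hence on the radial symmetry of $h$.

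The inequality behind these results has no such hypothesis. When $h=\chi_C$, the last term in \eqref{f:per} is $(\chi_\Om*\chi_{-\Om}*\chi_C)(0)$. In this expression the kernel and the set have the same status, and the natural invariance is affine. More generally, for $m\geq3$, consider the {\it Riesz functional}
$$
\Lambda(E_1,\dots,E_m):=(\chi_{E_1}*\dots*\chi_{E_m})(0)\,.
$$
Among sets of given measures, it is maximized by balls centred at the origin \cite{Ri,Ro,BLL}. For $m=3$, Burchard \cite{Bu} determined all the maximizers: if none of the measures is too large, they are homothetic ellipsoids. Christ \cite{Ch1} proved the corresponding stability estimate; see \cite{CO} for more general functionals. These theorems play the role of the isoperimetric theorem. In this paper we prove the result which plays the role of Alexandrov's theorem, namely the classification of the {\it critical points} of $\Lambda$. To our knowledge it is new even for smooth convex bodies.

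We denote by $\PP$ the class of sets with positive finite measure and finite perimeter. Each of them is identified with its set of points of density one. By a {\it component} we mean an indecomposable component (see Section \ref{s:chords}); for instance, a connected open set in $\PP$ has a single component. Given $E_1,\dots,E_m\in\PP$, we introduce the continuous potentials
$$
u_j(x):=(\chi_{E_1}*\dots*\chi_{E_{j-1}}*\chi_{E_{j+1}}*\dots*\chi_{E_m})(-x)\,,
$$
so that $\Lambda=\int_{E_j}u_j$ for every $j$. We say that $(E_1,\dots,E_m)$ is {\it critical} if
\begin{equation}\label{f:crit}
u_j\ \text{ is constant on }\ \partial^*E_j\qquad\text{for } j=1,\dots,m\,.
\end{equation}
This is the Euler--Lagrange system for $\Lambda$ under the $m$ volume constraints. It says that each set has constant nonlocal curvature for the interaction generated by the other ones.

Our main result is the following.

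\begin{theorem}\label{t:main}
Let $d\geq2$, $m\geq3$, and let $(E_1,\dots,E_m)\in\PP^m$ be critical. For every $j$ let $F_j$ be a component of $E_j$, and assume that $\Lambda(F_1,\dots,F_m)>0$. Then one of the following holds:
\begin{itemize}
\item[(a)] $F_j=p_j+R_j\EE$ for every $j$, where $\EE$ is an ellipsoid centred at the origin, $\sum_jp_j=0$, and $R_j<\sum_{i\neq j}R_i$ for every $j$;
\item[(b)] $F_j\supset-\sum_{i\neq j}F_i$ for some $j$.
\end{itemize}
In particular, an $m$-tuple of indecomposable sets with $\Lambda>0$ is critical if and only if it satisfies {\rm(a)} or {\rm(b)}, and if and only if it maximizes $\Lambda$ among all measurable sets with the same measures.
\end{theorem}

Going back to \eqref{f:per}, we can now treat kernels on which no symmetry is imposed besides evenness. In its place we ask that $P_h(\Om)$ be stationary under the volume-preserving deformations of the level sets of $h$, as it is under those of $\Om$.

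\begin{theorem}\label{t:kernel}
Let $\Om\in\PP$ be bounded. Let $h\in L^1_{\rm loc}(\R^d)$ be even and non-negative, with $\{h>t\}$ of finite measure and finite perimeter for a.e.\ $t>0$. Assume that
\begin{itemize}
\item[(i)] $h*\chi_\Om$ is constant on $\partial^*\Om$;
\item[(ii)] for a.e.\ $t>0$, $g_\Om$ is constant on $\partial^*\{h>t\}$.
\end{itemize}
Let $F$ be a component of $\Om$ such that $h$ is not a.e.\ constant on $F-F$. Then $F$ is an ellipsoid $\{\|x-p\|<1\}$, for some Euclidean norm $\|\cdot\|$, and $h$ agrees a.e.\ on $F-F$ with a non-increasing function of $\|x\|$.
\end{theorem}

\begin{remark}[on the second alternative]
Case (b) is the one in which a set is so large that it puts no constraint on the others. By the Brunn--Minkowski inequality, it is excluded under Burchard's strict admissibility condition $|F_j|^{1/d}<\sum_{i\neq j}|F_i|^{1/d}$ for all $j$. For indecomposable sets it is also excluded when the constants in \eqref{f:crit} are positive, as is required in the definition of criticality in \cite{BF2}. No further nondegeneracy condition is needed.
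\end{remark}

\begin{remark}[on the hypotheses]
Unlike \cite{Bu,BF1,BF2}, we assume that the sets have finite perimeter, and we do not know whether Theorem \ref{t:main} holds for all measurable sets. We also stress that all the equations in \eqref{f:crit} are used. For a fixed anisotropic kernel which does not satisfy (ii), we make no claim on the shape of the $h$-critical sets.
\end{remark}

In the next two examples the system \eqref{f:crit} reduces to a single equation.

\begin{example}
Let $K=-K$ be a convex body such that
$$
|K\cap(x+K)|\quad\text{is constant for } x\in\partial K\,.
$$
Then $(K,K,K)$ is critical and (b) is impossible, so $K$ is an ellipsoid. Meyer, Reisner and Schmuckenschl\"ager \cite{MRS} reach this conclusion when, for some $\tau>0$, $|K\cap(x+\tau K)|$ is constant on {\it every} dilate of $\partial K$. The related theorem of Magnanini and Marini \cite{MM} uses a continuum of radii. Thus, for $\tau=1$, one dilate suffices.
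\end{example}

\begin{example}
Let $k\geq2$, and take $k$ copies of $E\in\PP$ and $k$ copies of $-E$. Then $\Lambda$ is a multiple of $\|\widehat{\chi_E}\|_{L^{2k}}^{2k}$, a functional studied in \cite{Ch2}; for $k=2$ it is the additive energy of $E$. If $E$ is critical, {\it all its components are ellipsoids of the same shape}. Indeed, given two components $F,G$, the $2k$-tuple $(F,-F,G,-G,F,-F,\dots)$ has $\Lambda>0$, and (b) is excluded by the Brunn--Minkowski inequality. Several components may occur: two equal balls form a critical set when they are far enough apart.
\end{example}

The method also applies to Brascamp--Lieb--Luttinger functionals. Let $L_1,\dots,L_m$ be linear forms spanning the dual of $\R^k$, $k\geq3$, any three of which are linearly independent. This is the case for the forms defining the Gowers norms. Let them act in the natural way from $(\R^d)^k$ to $\R^d$, and set
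$$
\Lambda_L(E_1,\dots,E_m):=\big|\{x\in(\R^d)^k\,:\,L_jx\in E_j\ \ \forall j\}\big|\,.
$$
For bounded sets in $\PP$, the density $u_j$ of the measure $E_j\mapsto\Lambda_L$ is of class $C^1$.

\begin{theorem}\label{t:bll}
Let $E_1,\dots,E_m\in\PP$ be bounded, and assume that the potentials $u_j$ of $\Lambda_L$ satisfy \eqref{f:crit}. If $F$ is a component of $E_j$, then either $F$ is an ellipsoid or $\nabla u_j=0$ on $\partial^*F$.
\end{theorem}

Since no reflection is available, the proofs do not use moving planes. We start from the deformation which slides all the chords parallel to a given direction towards a hyperplane. It goes back to \cite{Ro,BLL}, and Brock \cite{Br} developed it into a tool for proving the symmetry of critical points. It was applied to radial interaction energies in \cite{CHVY,GPSY}. The work closest in spirit to ours is that of Milman, Shabelman and Yehudayoff \cite{MSY}, who used it to identify the fixed points of the intersection body operator.

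For the functional $\Lambda$, stationarity under this deformation does not force the chords to be centred, because the convolution of intervals has flat parts. We extract from it a weaker piece of information: a vector field $N$ on the boundary which satisfies
$$
\big(N(x)+N(y)\big)\cdot(x-y)=0
$$
at the endpoints of almost every chord. We show that $N$ is not trivial by looking at the longest chords. We then prove, by linear algebra, that this identity characterizes ellipsoids among indecomposable sets of finite perimeter.

Section \ref{s:prel} contains the preliminaries, including this characterization. Theorem \ref{t:main} is proved in four steps in Section \ref{s:proof}, and Theorems \ref{t:kernel} and \ref{t:bll} in Section \ref{s:ext}.

\section{Preliminaries}\label{s:prel}

\subsection{On the chords of a set of finite perimeter}\label{s:chords}

Let $E\in\PP$. Up to $\HH$-null sets, its essential boundary $\partial^*E$ coincides with the reduced boundary, is covered by countably many $C^1$ hypersurfaces, and carries an outer unit normal $\nu$. Given $e\in S^{d-1}$, we write points as $x'+\tau e$, with $x'\in e^\perp$.

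We recall the slicing theorem (see \cite[Section 3.11]{AFP}). For a.e.\ $x'$, the set $\{\tau: x'+\tau e\in E\}$ is a finite union of bounded open intervals $I=(a,b)$ with disjoint closures. The line meets $\partial^*E$ exactly at the points $x_I^-:=x'+ae$ and $x_I^+:=x'+be$, and $\pm\nu(x_I^\pm)\cdot e>0$. We call these intervals, and the corresponding segments, the {\it chords} of $E$ in direction $e$. We write $c_I$ for the midpoint of $I$. Chords are measured by $dx'$ times the counting measure. For every Borel function $f\geq0$, the area formula gives
\begin{equation}\label{f:area}
\int_{e^\perp}\sum_I f(x_I^\pm)\,dx'=\int_{\partial^*E}f\,(\nu\cdot e)_\pm\,d\HH\,.
\end{equation}
In particular, the perimeter $P(E)$ is a dimensional constant times the total measure of the chords, averaged over $e$. Another consequence is the following:
\begin{equation}\label{f:sub}
\begin{array}{c}
\text{if $F\in\PP$, $F\subset E$ and $\HH(\partial^*F\setminus\partial^*E)=0$,}\\
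\text{then a.e.\ chord of $F$ is a chord of $E$.}
\end{array}
\end{equation}

A set $F\in\PP$ is {\it indecomposable} if it cannot be split into two sets of positive measure whose perimeters add up to $P(F)$. By \cite{ACMM}, every $E\in\PP$ is, in an essentially unique way, a countable disjoint union of indecomposable sets whose perimeters add up to $P(E)$. These are its components, and \eqref{f:sub} applies to each of them.

\begin{lemma}\label{l:conn}
Let $F\in\PP$ be indecomposable.
\begin{itemize}
\item[(i)] Let $G\subset F$ be measurable. If, for a.e.\ $e$, $G$ is equivalent to a union of chords of $F$ in direction $e$, then $|G|=0$ or $|F\setminus G|=0$.
\item[(ii)] $F$ is connected.
\item[(iii)] Let $S\subset\partial^*F$ be a Borel set. If, for a.e.\ $e$, a.e.\ chord has either both or none of its endpoints in $S$, then $S$ or $\partial^*F\setminus S$ is $\HH$-null.
\end{itemize}
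\end{lemma}

\proof
(i) On a.e.\ line, the numbers of intervals of $G$ and of $F\setminus G$ add up to that of $F$. Integrating, we get $P(G)+P(F\setminus G)=P(F)$.

(ii) Suppose that $F\subset U_0\cup U_1$, with $U_0,U_1$ open and disjoint. Each chord lies in one of them, so by (i) we have, say, $|F\cap U_0|=0$. Since $F$ consists of points of density one, $F\cap U_0=\emptyset$.

(iii) Let $G_e$ be the union of the chords in direction $e$ with endpoints in $S$, and let $\mu$ be the restriction of $\nu\,\HH$ to $S$. By \eqref{f:area}, $\partial_e\chi_{G_e}=-e\cdot\mu$ for a.e.\ $e$. Taking Fourier transforms,
$$
i(\xi\cdot e)\,\widehat{\chi_{G_e}}(\xi)=-e\cdot\widehat\mu(\xi)\qquad\forall\xi\in\R^d\,.
$$
Hence $|e\cdot\widehat\mu(\xi)|\leq|F|\,|\xi\cdot e|$ for a.e.\ $e$, and so for every $e$. Thus $\widehat\mu(\xi)=-i\xi\,g(\xi)$ for a scalar function $g$. It follows that $\widehat{\chi_{G_e}}=g$ a.e., so that $G_e$ does not depend on $e$. By (i) it is equivalent to $\emptyset$ or to $F$, and the conclusion follows from \eqref{f:area}.
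\qed

\subsection{On convolutions of intervals}\label{s:1d}

\begin{lemma}\label{l:spline}
Let $r_1,\dots,r_p>0$, with $p\geq2$. Set $r:=\sum_ir_i$, $r_*:=(2\max_ir_i-r)_+$, and
$$\Phi:=\chi_{(-r_1,r_1)}*\dots*\chi_{(-r_p,r_p)}\,.$$
Then $\Phi$ is even and continuous, and it is $C^1$ if $p\geq3$. It is constant on $[0,r_*]$, has negative derivative on $(r_*,r)$, and vanishes on $[r,+\infty)$.
\end{lemma}

\proof
For $p=2$ the graph of $\Phi$ is a trapezoid. For $p\geq3$, let $\Psi,r',r_*'$ correspond to $r_2,\dots,r_p$. For $\gamma>0$ we have $\Phi'(\gamma)=\Psi(\gamma+r_1)-\Psi(|\gamma-r_1|)$. By induction this is non-positive, and it is negative exactly when $|\gamma-r_1|<r'$ and $\gamma+r_1>r_*'$. These two conditions amount to $r_*<\gamma<r$.
\qed

\medskip
Consider now $m\geq3$ intervals $I_j=(a_j,b_j)=(c_j-r_j,c_j+r_j)$, and let $\Phi$ correspond to $r_1,\dots,r_m$. We set
$$
\gamma:=\sum_jc_j\,,\qquad\varphi_j(\tau):=(\chi_{I_1}*\dots*\chi_{I_{j-1}}*\chi_{I_{j+1}}*\dots*\chi_{I_m})(-\tau)\,.
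$$
If $\Psi_j$ corresponds to the numbers $r_i$ with $i\neq j$, then $\varphi_j(\tau)=\Psi_j(\tau-c_j+\gamma)$. Therefore
\begin{equation}\label{f:force}
\varphi_j(b_j)-\varphi_j(a_j)=\Phi'(\gamma)\quad\forall j\,,\qquad\quad\sum_jc_j\big[\varphi_j(b_j)-\varphi_j(a_j)\big]=\gamma\,\Phi'(\gamma)\leq0\,.
\end{equation}
Equality holds in the last relation if and only if $\Phi'(\gamma)=0$. By Lemma \ref{l:spline}, this happens in three mutually exclusive situations.

\smallskip
$\bullet$ The intervals are {\it separated}: $|\gamma|\geq\sum_jr_j$. Then each $\varphi_j$ vanishes on $\overline{I_j}$.

\smallskip
$\bullet$ They are {\it nested}: $I_l\supset-\sum_{i\neq l}I_i$ for some $l$, which we call the {\it long} index. Then $r_l\geq\sum_{i\neq l}r_i$, the support of $\varphi_l$ lies in $\overline{I_l}$, and $\varphi_j$ is constant on $\overline{I_j}$ for $j\neq l$.

\smallskip
$\bullet$ They are {\it balanced}: $\gamma=0$ and $r_j<\sum_{i\neq j}r_i$ for every $j$. Then, by Lemma \ref{l:spline} applied to $\Psi_j$,
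\begin{equation}\label{f:bal}
\varphi_j(b_j)>0\,,\qquad\varphi_j'(b_j)=-\varphi_j'(a_j)<0\qquad\forall j\,.
\end{equation}

\subsection{On a characterization of ellipsoids}

\begin{proposition}\label{p:ell}
Let $F\in\PP$ be bounded and indecomposable. Let $N:\partial^*F\to\R^d$ be a Borel map which does not vanish $\HH$-a.e. Assume that, for a.e.\ $e$ and a.e.\ chord $I$ in direction $e$,
\begin{equation}\label{f:two}
N(x_I^+)\cdot e=-N(x_I^-)\cdot e\geq0\,.
\end{equation}
Then $F$ is an ellipsoid.
\end{proposition}

\proof
Let $\sigma$ be the restriction of $\HH$ to $\partial^*F$. Let $W$ be the symmetric Borel set of the pairs $(x,y)$ in $\partial^*F$ such that a.e.\ point of the segment between them lies in $F$, $\nu(x)\cdot(y-x)<0$, and $\nu(y)\cdot(x-y)<0$. We put $W_x:=\{y:(x,y)\in W\}$. The following statements about a property are equivalent:
\begin{itemize}
\item[--] it holds for a.e.\ chord in a.e.\ direction;
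\item[--] for $\sigma$-a.e.\ $x$, it holds for the chord issuing from $x$ in a.e.\ inward direction;
\item[--] it holds $\sigma\otimes\sigma$-a.e.\ in $W$.
\end{itemize}
This follows from \eqref{f:area} and from the area formula for $y\mapsto(y-x)/|y-x|$, whose Jacobian is positive on $W_x$.

For a.e.\ $x$, \eqref{f:two} gives $N(x)\cdot e\geq0$ whenever $\nu(x)\cdot e>0$. Hence $N=n\nu$, with $n\geq0$. By \eqref{f:two} again, Lemma \ref{l:conn} (iii) applies to $\{n>0\}$, so $n>0$ a.e. We pass to homogeneous coordinates by setting
$$
\hat x:=(x,1)\in\R^{d+1}\,,\qquad\hat N(x):=\big(N(x),-N(x)\cdot x\big)\in\R^{d+1}\,.
$$
Thus $\hat N(x)\cdot\hat y=N(x)\cdot(y-x)$. After removing a null set from $W$, we have
\begin{equation}\label{f:sym}
\hat N(x)\cdot\hat x=0\,,\qquad\hat N(x)\cdot\hat y=\hat N(y)\cdot\hat x\neq0\qquad\forall(x,y)\in W\,.
\end{equation}

\smallskip
{\it The map $\hat N$ is piecewise linear.} For a.e.\ $x$, the set $W_x$ is not contained in a hyperplane, even up to a null set. Indeed, a.e.\ inward ray from $x$ reaches $W_x$ within the distance $D:={\rm diam}\,F$, and no hyperplane has this property. So $W_x^{d+1}$ contains a set of positive measure of affinely independent $(d+1)$-tuples.

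Let $S\subset\partial^*F$ have positive measure. By Fubini's theorem, there are affinely independent points $y_0,\dots,y_d$ such that $S\cap W_{y_0}\cap\dots\cap W_{y_d}$ has positive measure. On this set, the equations $\hat N(x)\cdot\hat y_i=\hat N(y_i)\cdot\hat x$ determine $\hat N(x)$ as a linear function of $\hat x$. By exhaustion, we obtain a countable partition of $\partial^*F$, up to a null set, into pieces $S_\alpha$ of positive measure, and matrices $M_\alpha$, such that
$$
\hat N(x)=M_\alpha\hat x\qquad\forall x\in S_\alpha\,.
$$
We may also assume that each piece is either {\it flat}, that is, contained in a hyperplane, or {\it curved}, that is, it meets every hyperplane in a null set.

Let $V_\alpha$ be the span of $\{\hat x:x\in S_\alpha\}$. Its dimension is $d$ for a flat piece and $d+1$ for a curved one, and every subset of $S_\alpha$ of positive measure has the same span. We write $\alpha\sim\beta$ if $W\cap(S_\alpha\times S_\beta)$ has positive measure. In this case, \eqref{f:sym} and Fubini's theorem give
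\begin{equation}\label{f:bil}
M_\alpha v\cdot w=M_\beta w\cdot v\qquad\forall v\in V_\alpha,\ \forall w\in V_\beta\,.
\end{equation}

\smallskip
{\it There is a curved piece whose matrix is not antisymmetric.} Suppose the contrary. Consider a flat piece, with $V_\alpha=\ell^\perp$. Since $N$ is parallel to $\nu$, we have $\hat N\in\R\ell$ a.e.\ on $S_\alpha$. Hence $M_\alpha v=(\zeta\cdot v)\ell$ on $V_\alpha$, for some vector $\zeta$, and we may replace $M_\alpha$ by $v\mapsto(\zeta\cdot v)\ell-(\ell\cdot v)\zeta$. So we can assume that all the matrices are antisymmetric.

Let $\alpha\sim\beta$. By \eqref{f:bil}, the antisymmetric matrix $A:=M_\alpha+M_\beta$ satisfies $Av\cdot w=0$ on $V_\alpha\times V_\beta$. We claim that $A=0$. If one of the two pieces is curved, $A$ vanishes on a hyperplane, and the claim follows because its rank is even. If both are flat, then $V_\alpha\neq V_\beta$, because $\hat N(x)\cdot\hat y\neq0$ in \eqref{f:sym}. So $V_\alpha\cap V_\beta\subset\ker A$. On the two-dimensional quotient, the form $Av\cdot w$ vanishes on a pair of independent vectors, and hence identically.

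Thus $M_\beta=-M_\alpha$ whenever $\alpha\sim\beta$. By Lemma \ref{l:conn} (iii), all the matrices agree up to the sign. Hence $N(x)=\pm(Bx+b)$ a.e., for a fixed antisymmetric $d\times d$ matrix $B$ and a fixed $b\in\R^d$. If $b=-Bp$ for some $p$, set $X(x):=x-p$. Otherwise choose $v\in\ker B$ with $b\cdot v=1$, and set $X(x):=x-(b\cdot x)v$. In both cases $X\cdot(Bx+b)=0$, so $X\cdot\nu=0$ a.e.\ on $\partial^*F$. Since ${\rm div}X$ equals $d$ or $d-1$, the divergence theorem gives $|F|=0$, a contradiction.

\smallskip
{\it Conclusion.} Let $S_\alpha$ be a curved piece for which the polynomial $Q(x):=M_\alpha\hat x\cdot\hat x$ is not zero. By \eqref{f:sym}, $Q=0$ on $S_\alpha$. If $\beta\sim\alpha$, we can take $v=w=\hat y$ in \eqref{f:bil}, because $V_\alpha=\R^{d+1}$. This shows that $Q=0$ also on $S_\beta$. We can therefore fix $x\in S_\alpha$ such that, for a.e.\ inward direction $e$, there is a chord from $x$ to a point $x+t(e)e$ at which $Q$ vanishes.

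Write $Q(x+z)=p\cdot z+q(z)$, with $q$ a quadratic form. Then $p\cdot e+t(e)q(e)=0$, with $0<t(e)\leq D$. In particular $p\neq0$, and by continuity and homogeneity
\begin{equation}\label{f:pq}
|p\cdot z|\,|z|\leq D\,|q(z)|\qquad\forall z\in\R^d\,.
\end{equation}
So $q$ has a constant sign on the half-space $\{p\cdot z>0\}$. Being even, it is semidefinite, and we may assume that $q\geq0$. If $q(v)=0$ with $v\neq0$, then $p\cdot v=0$ and $q(v+\varepsilon p)=\varepsilon^2q(p)$, which contradicts \eqref{f:pq} for small $\varepsilon>0$. Hence $G:=\{Q<0\}$ is an ellipsoid with $x\in\partial G$.

Almost every chord of $G$ issuing from $x$ is a chord of $F$. Thus $G\subset F$ and $\HH(\partial G\setminus\partial^*F)=0$. By \eqref{f:sub} and Lemma \ref{l:conn} (i), $F=G$.
\qed

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

{\bf Outline.} Fix $(E_1,\dots,E_m)\in\PP^m$ and a direction $e$. A {\it cell} consists of points $x_1',\dots,x_m'\in e^\perp$ with $\sum_jx_j'=0$, together with a chord $I_j$ of $E_j$ on the line through $x'_j$, for each $j$. To a cell we attach the objects $\gamma,\Phi,\varphi_j$ of Section \ref{s:1d}.

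Let $\mm$ be the measure on cells given by the Lebesgue measure in any $m-1$ of the variables $x'_j$, times the counting measure. Let $\mm_I$ be the analogous measure on the cells whose $j$-th chord is a given chord $I$ of $E_j$. If $I$ lies on the line through $x'$, Fubini's theorem gives
\begin{equation}\label{f:fub}
u_j(x'+\tau e)=\int\varphi_j(\tau)\,d\mm_I\qquad\forall\tau\in\R\,.
\end{equation}
We say that $(E_1,\dots,E_m)$ is {\it in equilibrium} if, for a.e.\ $e$, $\mm$-a.e.\ cell is separated, nested or balanced.

In Step 1 we show that the components of a critical $m$-tuple are in equilibrium. In Steps 2--4 we prove the following statement.

\begin{proposition}\label{p:eq}
Let $F_1,\dots,F_m\in\PP$ be indecomposable and in equilibrium, with $\Lambda(F_1,\dots,F_m)>0$. Then {\rm(a)} or {\rm(b)} holds.
\end{proposition}

\subsection{Step 1 (criticality implies equilibrium)}

\

\smallskip
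$\bullet$ {\it Claim 1. If $(E_1,\dots,E_m)$ is critical, it is in equilibrium. If it is in equilibrium, so is $(F_1,\dots,F_m)$, for any components $F_j$ of $E_j$.}

\smallskip
For $E\in\PP$ and a continuous function $u\geq0$, set
$$
\mathcal V_e(E,u):=\int_{e^\perp}\sum_Ic_I\big[u(x_I^+)-u(x_I^-)\big]\,dx'\,.
$$
Both terms are absolutely integrable if $E$ is bounded, by \eqref{f:area}, or if $u=0$ on $\partial^*E$. One of these two cases occurs for the pair $(E_j,u_j)$ whenever $u_j$ is constant on $\partial^*E_j$. Indeed, $u_j$ tends to zero at infinity. So, if the constant is positive, $\partial^*E_j$ is bounded; then $E_j$ is bounded too, since $|E_j|<+\infty$ and $d\geq2$.

When all the $m$ pairs have this integrability, \eqref{f:fub} and \eqref{f:force} yield
\begin{equation}\label{f:vir}
\sum_{j=1}^m\mathcal V_e(E_j,u_j)=\int\gamma\,\Phi'(\gamma)\,d\mm\leq0\,.
\end{equation}
For a critical $m$-tuple, each term on the left vanishes. Hence $\Phi'(\gamma)=0$ for a.e.\ cell, which is the first assertion. The second one follows from \eqref{f:sub}.

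\medskip
From now on, $F_1,\dots,F_m$ are as in Proposition \ref{p:eq}. Cells and potentials refer to these sets, and $\nu_j$ denotes the outer normal to $F_j$.

\subsection{Step 2 (the case of a vanishing constant)}

\

\smallskip
$\bullet$ {\it Claim 2. Each $u_j$ is equal to a constant $\lambda_j\geq0$ a.e.\ on $\partial^*F_j$. If $\lambda_j=0$ for some $j$, then {\rm(b)} holds.}

\smallskip
By \eqref{f:force} and \eqref{f:fub}, $u_j$ takes the same value at the two endpoints of a.e.\ chord of $F_j$. The first assertion follows from Lemma \ref{l:conn} (iii), applied to the superlevel sets of $u_j$.

Assume that $\lambda_1=0$, and let $Z:=-(F_2+\dots+F_m)$. By Lemma \ref{l:conn} (ii), $Z$ is connected. Since each $F_i$ consists of points of density one, $u_1>0$ on $Z$. Hence $Z$ lies in a connected component $U$ of the open set $\{u_1>0\}$. As $\HH(U\cap\partial^*F_1)=0$, the function $\chi_{F_1}$ is constant on $U$. The constant is not $0$, since otherwise $\Lambda=0$. Therefore $Z\subset U\subset F_1$.

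\subsection{Step 3 (existence of balanced cells)}

We are left with the case in which all the constants $\lambda_j$ are positive. As in Step 1, the sets $F_j$ are then bounded.

\smallskip
$\bullet$ {\it Claim 3. For a.e.\ $e$, the balanced cells have positive measure.}

\smallskip
Suppose that, in some direction $e$, a.e.\ cell is separated or nested. Let $\bar r$ be the essential supremum of the half-lengths of the chords of $F_1,\dots,F_m$ in this direction. We may assume that it equals the essential supremum for $F_1$. Given $\eta>0$, let $F_i^\eta$ be the union of the chords of $F_i$ with half-length less than $\eta$. Then $|F_i^\eta|\to0$ as $\eta\to0$.

The chords $I$ of $F_1$ with half-length $r_1>\bar r-\eta$ have positive measure. For almost all of them,
$$
\lambda_1=u_1(x_I^+)=\int\varphi_1(b_1)\,d\mm_I\,.
$$
Only the nested cells with long index $l\neq1$ contribute to this integral. Since $m\geq3$, in each of them we can choose an index $i\notin\{1,l\}$, and we have
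$$r_i\leq r_l-r_1<\eta\,.$$
The cells whose $i$-th chord lies in $F_i^\eta$ contribute at most the potential obtained by replacing $F_i$ with $F_i^\eta$. This potential is bounded by $C|F_i^\eta|$, with $C$ depending only on the measures of the sets. So $\lambda_1\leq C\sum_{i\geq2}|F_i^\eta|$. Letting $\eta\to0$ we obtain $\lambda_1=0$, a contradiction.

\subsection{Step 4 (conclusion)}

For a chord $I$ of $F_1$, set
$$
\rho(I):=\int_{\{\text{balanced cells}\}}|\varphi_1'(b_1)|\,d\mm_I\,.
$$

$\bullet$ {\it Claim 4a. There is a Borel map $N:\partial^*F_1\to\R^d$ such that, for a.e.\ $e$ and a.e.\ chord $I$, we have $N(x_I^+)\cdot e=-N(x_I^-)\cdot e=\rho(I)$.}

\smallskip
$\bullet$ {\it Claim 4b. Alternative {\rm(a)} holds.}

\medskip
{\it Proof of Claim 4a.} The essential point is that $N$ must not depend on $e$. It has the form
$$
N(x):=-\int_{\partial^*F_2}\theta(x,y)\,\nu_2(y)\,d\HH(y)\,,
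$$
with $\theta$ a bounded Borel function. By \eqref{f:bal}, $\rho(I)$ does not change when $e$ is replaced by $-e$. So it is enough to consider $x=x_I^+$. By \eqref{f:area},
\begin{equation}\label{f:N}
N(x)\cdot e=-\int_{e^\perp}\sum_{I_2}\big[\theta(x,x_{I_2}^+)-\theta(x,x_{I_2}^-)\big]\,dx_2'\,.
\end{equation}

If $m\geq4$, we take $\theta(x,y):=(\chi_{F_3}*\dots*\chi_{F_m})(-x-y)$. The function $\psi:=\chi_{I_3}*\dots*\chi_{I_m}$ is continuous, and $\varphi_1'(\tau)=\psi(-\tau-b_2)-\psi(-\tau-a_2)$. Hence \eqref{f:N} and Fubini's theorem give
$$N(x)\cdot e=-\int\varphi_1'(b_1)\,d\mm_I\,.$$
In a separated or nested cell, the non-negative $C^1$ function $\varphi_1$ either vanishes at $b_1$ or is constant on $I_1$. In both cases $\varphi_1'(b_1)=0$. Only the balanced cells remain, and the claim follows from \eqref{f:bal}.

If $m=3$, the function $\varphi_1$ has corners, and contacts between the boundaries must be taken into account. Writing $z:=-x-y$, we set $\theta(x,y):=1$ if
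$$
z\in F_3\,,\qquad\text{or}\qquad z\in\partial^*F_3\ \text{ and }\ \nu_2(y)=\nu_1(x)=-\nu_3(z)\,,
$$
and $\theta(x,y):=0$ otherwise.

In a.e.\ cell, whenever three endpoints add up to zero, the three normals at those points are parallel. Indeed, the endpoints lie on countably many graphs of $C^1$ functions $f_1,f_2,f_3$ over $e^\perp$. The gradient of $f_1(x_1')+f_2(x_2')+f_3(-x_1'-x_2')$ vanishes a.e.\ on the zero set of this function, and there $\nabla f_1=\nabla f_2=\nabla f_3$.

Consequently, the second case in the definition of $\theta$ occurs exactly when $y$ is an upper endpoint and $z$ is a lower endpoint. Thus \eqref{f:N} becomes $N(x)\cdot e=-\int T\,d\mm_I$, where
$$
T:=\chi_{[a_3,b_3)}(-b_1-b_2)-\chi_{(a_3,b_3)}(-b_1-a_2)\,.
$$
On the other hand, the left derivative of $\varphi_1$ at $b_1$ is
$$
\varphi_1'(b_1^-)=\chi_{[a_3,b_3)}(-b_1-b_2)-\chi_{[a_3,b_3)}(-b_1-a_2)\,.
$$
So $T=\varphi_1'(b_1^-)$, unless $b_1=-a_2-a_3$ is the right endpoint of the support of $\varphi_1$, in which case $T=0$. In a balanced cell this exception is ruled out by \eqref{f:bal}, so $T=\varphi_1'(b_1)$. In a separated or nested cell, either the exception occurs or $\varphi_1'(b_1^-)=0$, so $T=0$. This proves the claim.
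\qed

\medskip
{\it Proof of Claim 4b.} By Claim 3 and \eqref{f:bal}, the map $N$ of Claim 4a does not vanish a.e. Proposition \ref{p:ell} then shows that $F_1$ is an ellipsoid. The same argument applies to every index, so
$$
F_j=\{x: A_j(x-p_j)\cdot(x-p_j)<1\}\,,
$$
with $A_j$ symmetric and positive definite. The chord of $F_j$ on the line through $x'_j$ has midpoint
$$c_j=w_j\cdot(p_j-x_j')\,,\qquad\text{where }\ w_j:=\frac{A_je}{A_je\cdot e}\,.$$
Thus $\gamma$ is the restriction of an affine function on the space $\{\sum_jx_j'=0\}$. By Claim 3, for a.e.\ $e$ this function vanishes on a set of positive measure, and hence identically. Since $w_j\cdot e=1$, we infer that
$$w_1=\dots=w_m\qquad\text{and}\qquad w_1\cdot\sum_jp_j=0\,.$$
As this holds for a.e.\ $e$, the matrices $A_j$ are proportional and $\sum_jp_j=0$. So $F_j=p_j+R_j\EE$. Finally, $R_j\geq\sum_{i\neq j}R_i$ would give $\lambda_j=0$.
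\qed

\medskip
This completes the proof of Proposition \ref{p:eq}. Together with Claim 1, it gives the first part of Theorem \ref{t:main}.

It remains to check the equivalences. In case (a), the sets are maximizers by the rearrangement inequality \cite{BLL} and affine invariance. In case (b), $\Lambda$ attains the trivial upper bound $\prod_{i\neq j}|F_i|$. Finally, let $(F_1,\dots,F_m)$ be a maximizer. Then $F_j$ maximizes $\int_Fu_j$ among the sets $F$ with $|F|=|F_j|$. So, for some $\lambda_j$, we have $\{u_j>\lambda_j\}\subset F_j\subset\{u_j\geq\lambda_j\}$ up to null sets. Since $u_j$ is continuous, it equals $\lambda_j$ on $\partial^*F_j$.
\qed

\section{Proof of Theorems \ref{t:kernel} and \ref{t:bll}}\label{s:ext}

\subsection{General kernels}

Let $C_t:=\{h>t\}$, and let $u_1^t,u_2^t,u_3^t$ be the potentials of the triple $(\Om,-\Om,C_t)$. Since $h$ is even, the layer-cake formula gives
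$$
\int_0^{+\infty}u_1^t(x)\,dt=\int_0^{+\infty}u_2^t(-x)\,dt=(h*\chi_\Om)(x)\,,\qquad u_3^t=g_\Om\,.
$$
The function $h*\chi_\Om$ is continuous, because $\Om$ is bounded. We write \eqref{f:vir} for a.e.\ $t$ and integrate in $t$. The third term on the left vanishes for a.e.\ $t$ by (ii). The integrals of the first two terms vanish by (i) and Fubini's theorem. Since the integrand on the right has a sign, $(\Om,-\Om,C_t)$ is in equilibrium for a.e.\ $t$.

Fix such a $t$, and a component $C$ of $C_t$. By Claim 1, the triple $(F,-F,C)$ is in equilibrium. If $\Lambda(F,-F,C)=\int_Cg_F$ vanishes, then $|C\cap(F-F)|=0$, because $g_F>0$ on $F-F$. Otherwise Proposition \ref{p:eq} applies. In case (b), the Brunn--Minkowski inequality shows that the large set cannot be $F$ or $-F$, so $C\supset F-F$. In case (a), $F$ is an ellipsoid, and $C$ is a homothetic ellipsoid centred at the origin and contained in $F-F$.

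Hence, for a.e.\ $t$, the set $C_t\cap(F-F)$ is equivalent to $\emptyset$, to $F-F$, or to such an ellipsoid. As $h$ is not a.e.\ constant on $F-F$, the last case occurs for a set of levels of positive measure. This proves Theorem \ref{t:kernel}.
\qed

\begin{remark}[on radial kernels]
If $h$ is radial and non-increasing, then (ii) can be omitted. Indeed, the chords of $C_t$ have $c_I=0$, so the third term in \eqref{f:vir} vanishes anyway. In that case $F$ is a ball, in agreement with \cite{BF2}.
\end{remark}

\subsection{Brascamp--Lieb--Luttinger functionals}

We may assume that $j=1$. Choose $w\in\R^k$ with $L_1w=1$. For $i\geq2$, let $u_{1i}(x,y)$ be the density of the measure $E_1\times E_i\mapsto\Lambda_L$. Each of the remaining forms is non-constant on $\ker L_1\cap\ker L_i$, so $u_{1i}$ is continuous, by the continuity of translations in $L^1$. Translating the variable of integration in the direction $w$, we find
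\begin{equation}\label{f:grad}
\nabla u_1(x)=-\sum_{i\geq2}(L_iw)\int_{\partial^*E_i}u_{1i}(x,y)\,\nu_i(y)\,d\HH(y)\,.
\end{equation}
In particular $u_1$ is of class $C^1$.

A cell is now a point $x'\in(e^\perp)^k$, together with a chord $I_i$ of $E_i$ on the line through $L_ix'$, for each $i$. The functions $\varphi_i$ are the potentials of $I_1,\dots,I_m$ for the one-dimensional functional. They are $C^1$, by the analogue of \eqref{f:grad} in dimension one. Formula \eqref{f:fub} still holds. Moreover, \eqref{f:grad}, \eqref{f:area} and Fubini's theorem give
\begin{equation}\label{f:der}
e\cdot\nabla u_1(x'+\tau e)=\int\varphi_1'(\tau)\,d\mm_I\,.
\end{equation}

For each cell, consider the convex polytopes
$$
\Pi(s):=\{t\in\R^k:\ |L_it-s\,c_i|<r_i\ \ \forall i\}\,,\qquad s\in\R\,.
$$
The function $v(s):=|\Pi(s)|$ is even. By the Brunn--Minkowski inequality, $v^{1/k}$ is concave on its support. Hence
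$$
\sum_ic_i\big[\varphi_i(b_i)-\varphi_i(a_i)\big]=v'(1)\leq0\,.
$$
Integrating over the cells as in Step 1, we deduce from \eqref{f:crit} that $v'(1)=0$ for a.e.\ cell. If $\Pi(1)\neq\emptyset$, this forces $v$ to be constant on $[-1,1]$. Since $\Pi(0)\supset\frac12\big(\Pi(1)+\Pi(-1)\big)$ and $\Pi(-1)=-\Pi(1)$, the equality case of the Brunn--Minkowski inequality shows that $\Pi(1)$ is centrally symmetric.

We claim that $\varphi_1'(b_1)=-\varphi_1'(a_1)\leq0$ in such a cell. If $\varphi_1$ vanishes at both endpoints, both derivatives are zero. Otherwise $\Pi(1)$ is nonempty and has a facet in one of the hyperplanes $\{L_1=a_1\}$ and $\{L_1=b_1\}$. The opposite facet lies in the other hyperplane, since no other form is proportional to $L_1$. On $I_1$, the function $\varphi_1$ is a constant multiple of the area of the sections of $\Pi(1)$. It is therefore symmetric about $c_1$ and unimodal, and the claim follows.

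By \eqref{f:der} and \eqref{f:sub}, the field $N:=-\nabla u_1$ satisfies \eqref{f:two} on every component $F$ of $E_1$. By Proposition \ref{p:ell}, either $F$ is an ellipsoid, or $\nabla u_1=0$ a.e.\ on $\partial^*F$. In the second case $\nabla u_1=0$ on the whole of $\partial^*F$, by continuity. This proves Theorem \ref{t:bll}.
\qed

\end{document}
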